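# Hodge theory and fundamental groups of compact locally conformally Kähler manifolds

Claude

*Autonomous unpublished manuscript*

**Abstract.** Let $M$ be any compact locally conformally Kähler manifold which is not globally conformally Kähler. We prove that the cohomology of $M$ with coefficients in a generic power of the weight bundle satisfies the $\partial\bar\partial$-lemma, Hodge decomposition, Hodge symmetry and hard Lefschetz. We deduce that the Todd genus of $M$ vanishes. We also prove that $\pi_1(M)$ is an ascending HNN extension of a finitely generated group. These results give topological obstructions to the existence of locally conformally Kähler metrics in all complex dimensions $n\ge2$.

## 1. Introduction

Throughout, $M$ is a compact connected complex manifold of dimension $n\ge2$. A Hermitian form $\omega$ is *locally conformally Kähler* (LCK) if $d\omega=\theta\wedge\omega$ for a closed real form $\theta$, the Lee form. It is *strict* if $\theta$ is not exact.

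For $t\in\mathbb C$, let $L^t$ be the trivial line bundle with the flat connection $d-t\theta$. Write $H^k(M,L^t)$ for its de Rham (Morse–Novikov) cohomology and $H^{p,q}(M,L^t)$ for its Dolbeault cohomology. The form $\omega$ defines a class in $H^2(M,L^1)$.

### Previous results

Ornea and Verbitsky [OV1] described compact Vaisman manifolds, those with $\theta$ parallel, as fibrations over a circle with Sasakian fibres. In general one must first deform the structure [OV4]. The natural question is how much of Kähler topology, and of this fibration, survives on an arbitrary LCK manifold. The known answers concern special classes.

* **Cohomology.** Morse–Novikov cohomology vanishes on Vaisman manifolds [LLMP]. It has been computed for the known LCK surfaces [Ot] and for Oeljeklaus–Toma manifolds [IO]. The conjecture that a strict LCK manifold must have an odd Betti number in some odd degree was disproved in [OT].
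* **Hodge theory.** A twisted $\partial\bar\partial$-lemma was proposed in [OV2] and disproved by Goto [Go]. Ornea, Verbitsky and Vuletescu [OVV] proved it for generic $L^t$ on LCK manifolds *with potential*, where the groups concerned vanish. Perri [P] proved the untwisted equality $b_k=\sum h^{p,q}$ for Kato manifolds.
* **Fundamental groups.** Restrictions are known for manifolds with potential [OV3]. Kokarev and Kotschick [KK] excluded non-abelian free groups for surfaces and for pluricanonical metrics. Strict pluricanonical LCK metrics are Vaisman [MM].

For arbitrary strict LCK manifolds, recent work excludes balanced metrics [GO, PSY] and holomorphic product decompositions [St]. These theorems restrict the complex structure. To my knowledge, for $n\ge3$ no restriction on the underlying smooth manifold was known beyond $b_1>0$ and the existence of an almost complex structure.

### New results

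In Theorems A–C, $(M,\omega,\theta)$ is any compact strict LCK manifold.

**Theorem A.** *For all $t$ outside a closed discrete subset of $\mathbb C$, the following hold.*

1. *The $\partial\bar\partial$-lemma holds for $L^t$-valued forms, and*
$$H^k(M,L^t)\cong\bigoplus_{p+q=k}H^{p,q}(M,L^t).$$
2. *The dimensions $b_k(\theta)$ and $h^{p,q}(\theta)$ of these spaces do not depend on $t$, and $h^{p,q}(\theta)=h^{q,p}(\theta)$.*
3. *For $k\le n$, cup product with $[\omega]^{n-k}$ is an isomorphism*
$$H^k(M,L^t)\longrightarrow H^{2n-k}(M,L^{t+n-k}).$$

The numbers $b_k(\theta)$ are the Novikov Betti numbers of the Lee class. They are therefore even for odd $k$, and $b_k(\theta)\le b_{k+2}(\theta)$ for $k<n$. They need not vanish: blowing up a point increases $b_{2j}(\theta)$ by one for $0<j<n$.

Call a prime divisor $D\subset M$ *Lee-exact* if $\theta$ becomes exact on a resolution of $D$.

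**Theorem B.**

1. *If $p$ or $q$ belongs to $\{0,n\}$, then $h^{p,q}(\theta)=0$. Consequently*
$$\int_M\operatorname{td}(M)=\chi(M,\mathcal O_M)=0.$$
2. *$M$ contains at most $b_2(\theta)$ Lee-exact prime divisors.*

Let $X$ be the universal cover of $M$ and $\Gamma$ its deck group. Choose $\psi\in C^\infty(X,\mathbb R)$ with $d\psi=-\theta$. Then $\gamma^*\psi=\psi+\lambda(\gamma)$ for a nonzero homomorphism $\lambda:\Gamma\to\mathbb R$, and $\tilde\omega=e^\psi\omega$ is Kähler.

The Bieri–Neumann–Strebel invariant $\Sigma^1(\Gamma)$ consists of the rays of nonzero homomorphisms $\chi:\Gamma\to\mathbb R$ for which $\{\chi\ge0\}$ spans a connected subgraph of the Cayley graph. It does not depend on the finite generating set.

**Theorem C.** *For every $s\in\mathbb R$, the set $\{\psi>s\}\subset X$ has exactly one connected component on which $\psi$ is unbounded. The ray of $\lambda$ belongs to $\Sigma^1(\Gamma)$, and $\Gamma$ is an ascending HNN extension of a finitely generated group.*

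Thus $\pi_1(M)$ is the mapping torus of an injective endomorphism of a finitely generated group. This is a group-theoretic form of the fibration in [OV1] that needs no hypothesis on the metric.

**Corollary D.**

1. *The fundamental group of a compact strict LCK manifold has vanishing first $\ell^2$-Betti number and deficiency at most one.*
2. *The fundamental group of a compact LCK manifold, strict or not, is never a nontrivial free product.*
3. *For $n\ge3$, the manifold*
$$N_n=(S^1\times S^{2n-1})\,\#\,(S^2\times S^{2n-2})\,\#\,(S^3\times S^{2n-3})$$
*is parallelizable and locally conformally symplectic, and has fundamental group $\mathbb Z$. It is not homotopy equivalent to any compact LCK manifold.*

The exceptional set in Theorem A is necessary. On $(\mathbb C^n\setminus0)/\langle2\rangle$, the form $dz_1$ violates the $\partial\bar\partial$-lemma for $t=1/2$. We make no claim about $t=0$.

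### Method

For $k$-forms, the Kähler metric on $X$ gives harmonic representatives when $\operatorname{Re}t=(k-n)/2$. It allows the usual integration by parts when $\operatorname{Re}t=(k-n+1)/2$. Kähler Hodge theory needs both facts, and we combine them by analytic continuation in $t$. Holomorphic families of this kind are familiar from Novikov theory and end-periodic analysis [T].

The proof of Theorem C draws on the use of harmonic functions to study ends of Kähler manifolds [Gr, ABR, NR], and on ideas of Simpson [Si] and Delzant [D]. Here the Kähler metric is incomplete and $\lambda(\Gamma)$ may be dense. We deal with both difficulties by averaging over all components of all the sets $\{\psi>s\}$.

## 2. Preliminaries

### Weighted forms

A form $\alpha$ on $X$ has *weight $t$* if $\gamma^*\alpha=e^{t\lambda(\gamma)}\alpha$ for all $\gamma\in\Gamma$. Let $A^k_t$ be the space of smooth complex $k$-forms of weight $t$. Multiplication by $e^{t\psi}$ identifies $L^t$-valued forms on $M$ with $A^\bullet_t$, compatibly with $d,\partial,\bar\partial$. The form $\tilde\omega$ has weight $1$, and forms of weight $0$ descend to $M$.

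The Hodge star $*$ and all formal adjoints refer to $\tilde\omega$. The star raises the weight of a $k$-form by $n-k$. Hence, for $D\in\{d,\partial,\bar\partial\}$,
$$D:A^k_t\to A^{k+1}_t,\qquad D^*:A^k_t\to A^{k-1}_{t-1}.$$

If $\alpha\in A^k_t$, $\beta\in A^k_{t'}$ and $t+\overline{t'}=k-n$, then $\alpha\wedge*\bar\beta$ has weight $0$, and we put
$$\langle\alpha,\beta\rangle=\int_M\alpha\wedge*\bar\beta.$$
This is the $L^2(M,\omega)$ product of $e^{-t\psi}\alpha$ and $e^{-t'\psi}\beta$. Stokes' theorem on $M$ gives
$$\langle D\alpha,\beta\rangle=\langle\alpha,D^*\beta\rangle
\qquad(\alpha\in A^{k-1}_t,\ \beta\in A^k_{t'},\ t+\overline{t'}=k-n).\tag{1}$$

### The Gauduchon normalization

Our statements are invariant under conformal changes of $\omega$. By Gauduchon's theorem [Ga], we may assume that $\theta$ is coclosed for $\omega$.

Pointwise norms, gradients and $\Delta=\operatorname{div}\nabla$ will refer to $\omega$, so $\Delta\psi=0$. Put
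$$m=n-1,\qquad \Delta_\psi=\Delta+m\nabla\psi\cdot\nabla,\qquad V=e^{-m\psi}.$$
The Laplacian of $\tilde\omega$ on functions is $e^{-\psi}\Delta_\psi$. A *harmonic function* will mean a solution of $\Delta_\psi f=0$. With $dd^c=2i\partial\bar\partial$, we have
$$dd^cf\wedge\omega^{n-1}=\tfrac1n(\Delta_\psi f)\,\omega^n,\qquad
\Delta_\psi\psi=m|\theta|^2,\qquad\Delta_\psi V=0.\tag{2}$$
For every function or distribution $f$ on $M$, we also have $\int_M(\Delta_\psi f)\,\omega^n=0$.

### Holomorphic families

A property holds *generically* if it holds outside a closed discrete subset of $\mathbb C$. A function on $\mathbb C$ which is constant on a punctured neighbourhood of every point is generically constant. Its generic value is attained on every real line, outside a discrete subset.

**Lemma 1.** *Let $P_t=P_0+tB$ act between vector bundles on $M$, where $P_0$ has order one and $B$ has order zero. Fix $t_0\in\mathbb C$.*

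1. *Suppose $P_0$ has injective symbol. Then there are $e_1(t),\dots,e_r(t)\in\ker P_t$, holomorphic near $t_0$ with values in $L^2$, which form a basis of $\ker P_t$ for $t\ne t_0$ near $t_0$.*
2. *Suppose each $P_t$ is the differential of an elliptic complex. Then the dimensions of its cohomology groups are constant for $t\ne t_0$ near $t_0$.*

*Proof.* In the first case, $P_{t_0}:W^{1,2}\to L^2$ has finite-dimensional kernel $K$ and closed range $R$. The block $K^\perp\to R$ of $P_t$ is invertible near $t_0$. Eliminating this block identifies $\ker P_t$, holomorphically in $t$, with the kernel of a holomorphic family $S(t):K\to R^\perp$. Choose a minor of $S$ of maximal size among those not identically zero. Cramer's rule gives the $e_i(t)$.

In the second case, use the Sobolev space $W^{N-k,2}$ in degree $k$, with $N$ large, and the Hodge decomposition at $t_0$. The blocks from coexact to exact forms remain invertible near $t_0$. Eliminating them leaves a holomorphic family of finite-dimensional complexes with the same cohomology. Its ranks are constant on a punctured neighbourhood of $t_0$. ∎

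## 3. Proof of Theorem A

For $D\in\{d,\partial,\bar\partial\}$, let $H^k_D(t)$ be the cohomology of $(A^\bullet_t,D)$, and put
$$K^k_D(t)=\{\alpha\in A^k_t:D\alpha=0,\ D^*\alpha=0\},\qquad
\mathcal H^k_t=K^k_\partial(t)\cap K^k_{\bar\partial}(t).$$
Then $\mathcal H^k_t\subset K^k_D(t)$ for all three choices of $D$. The space $\mathcal H^k_t$ is the sum of its $(p,q)$-parts $\mathcal H^{p,q}_t$.

The operators $e^{-t\psi}De^{t\psi}$ and $e^{-(t-1)\psi}D^*e^{t\psi}$ descend to $M$ and have the form $P_0+tB$. By Lemma 1, all the spaces just defined have generically constant finite dimension.

**Step 1: generically $\dim K^k_D(t)=\dim H^k_D(t)$.**

Suppose $\operatorname{Re}t=(k-n)/2$. Then $\langle\ ,\ \rangle$ is an $L^2$ inner product on $A^k_t$. By (1), a form $\alpha\in A^k_t$ satisfies $D^*\alpha=0$ exactly when it is orthogonal to $DA^{k-1}_t$. The Hodge theorem for elliptic complexes gives $K^k_D(t)\cong H^k_D(t)$. The two dimensions agree on this line, so their generic values agree.

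**Step 2: generically $K^k_D(t)=\mathcal H^k_t$.**

Suppose $\operatorname{Re}t=(k-n+1)/2$. Now $\langle\ ,\ \rangle$ is an inner product on both $A^{k+1}_t$ and $A^{k-1}_{t-1}$. For $\alpha\in A^k_t$ and $\square_D=DD^*+D^*D$, formula (1) gives
$$\langle\square_D\alpha,\alpha\rangle=\|D\alpha\|^2+\|D^*\alpha\|^2.$$
Thus $K^k_D(t)$ is the kernel of $\square_D$ on $A^k_t$. Since $\tilde\omega$ is Kähler, $\square_d=2\square_\partial=2\square_{\bar\partial}$. The three spaces $K^k_D(t)$ therefore equal $\mathcal H^k_t$ on this line. Their generic dimensions agree, so the inclusions $\mathcal H^k_t\subset K^k_D(t)$ are generically equalities.

**Step 3: generically $\mathcal H^k_t\to H^k_D(t)$ is an isomorphism.**

Put $t^\dagger=k-n-\bar t$ and consider the pairing
$$\langle\ ,\ \rangle:\mathcal H^k_t\times\mathcal H^k_{t^\dagger}\to\mathbb C.\tag{3}$$
It is antilinear in the second variable. Its matrix in the local bases of Lemma 1 is therefore holomorphic in $t$, and its rank is generically constant. On the line $t=t^\dagger$ it is positive definite. Hence it is generically nondegenerate.

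By (1), every $D$-exact form in $A^k_t$ annihilates $\mathcal H^k_{t^\dagger}$. So $\mathcal H^k_t\to H^k_D(t)$ is generically injective. By Steps 1 and 2, it is generically bijective.

Taking $D=d$ and $D=\bar\partial$ gives the Hodge decomposition. Complex conjugation maps $\mathcal H^{p,q}_t$ onto $\mathcal H^{q,p}_{\bar t}$, which gives Hodge symmetry.

**Step 4: the $\partial\bar\partial$-lemma.**

Take $t$ generic, and let $N^k\subset A^k_t$ be the annihilator of $\mathcal H^k_{t^\dagger}$. The space $N^\bullet$ is bigraded and contains the images of $\partial$ and $\bar\partial$. By the nondegeneracy of (3),
$$A^\bullet_t=\mathcal H^\bullet_t\oplus N^\bullet$$
as double complexes. By Step 3, $N^\bullet$ is acyclic for both $\partial$ and $\bar\partial$.

We show by induction on $q$ that every $\alpha\in N^{p,q}$ with $\partial\alpha=\bar\partial\alpha=0$ lies in $\partial\bar\partial N$. For $q=0$, acyclicity gives $\alpha=0$. Otherwise write $\alpha=\bar\partial\beta$ with $\beta\in N^{p,q-1}$. The induction hypothesis applies to $\partial\beta$, so $\partial\beta=\partial\bar\partial\sigma$ with $\sigma\in N$. Then $\beta-\bar\partial\sigma=\partial\tau$ for some $\tau\in N$, and $\alpha=\bar\partial\partial\tau$.

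Every $d$-, $\partial$- or $\bar\partial$-exact form lies in $N$, so the $\partial\bar\partial$-lemma follows.

**Step 5: hard Lefschetz.**

By the Kähler identities, the common kernel of $\partial,\bar\partial,\partial^*,\bar\partial^*$ on $X$ is preserved by $\tilde\omega\wedge$ and by its pointwise adjoint $\Lambda$. The inverse of the pointwise isomorphism $\tilde\omega^{n-k}\wedge$ on $k$-forms is a polynomial in these two operators. Thus
$$\tilde\omega^{n-k}\wedge:\mathcal H^k_t\to\mathcal H^{2n-k}_{t+n-k}$$
is bijective for every $t$. Apply Step 3 at $t$ and at $t+n-k$. ∎

## 4. Proof of Theorem B

We use the standard degree argument.

**Lemma 2.** *Let $E$ be a holomorphic vector bundle on $M$. If $\operatorname{Re}t$ is sufficiently negative, then $E\otimes L^t$ has no nonzero holomorphic section.*

*Proof.* Fix a Hermitian metric on $E$. Let $\sigma\ne0$ be a holomorphic section of weight $t$ of the pullback of $E$ to $X$. Then $dd^c\log|\sigma|^2\ge-C\omega$ as currents, where $C$ depends only on the curvature of $E$.

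The function $u=\log|\sigma|^2-2(\operatorname{Re}t)\psi$ descends to $M$. By (2),
$$0=\int_Mdd^cu\wedge\omega^{n-1}\ge-C\int_M\omega^n-\frac{2m}{n}\operatorname{Re}t\int_M|\theta|^2\omega^n.$$
Since $m>0$ and $\theta\not\equiv0$, this bounds $\operatorname{Re}t$ from below. ∎

*Proof of B(1).* Lemma 2 with $E=\Omega^p_M$ gives $h^{p,0}(\theta)=0$. Hodge symmetry and Step 5 give the other vanishings.

The Dolbeault operators of $\mathcal O_M$ and $L^t$ differ by a term of order zero, so the two complexes have the same index. Hence
$$\chi(M,\mathcal O_M)=\sum_q(-1)^qh^{0,q}(\theta)=0.$$
By the Atiyah–Singer theorem, this is the Todd genus.

*Proof of B(2).* Let $D_1,\dots,D_r$ be distinct Lee-exact prime divisors. Choose a generic $t$ for which Lemma 2 applies to $E=\Omega^1_M\otimes\mathcal O(\sum D_j)$.

On a resolution of $D_j$, the pullback of $L^t$ has a nonzero flat section. Its direct image is a closed $L^t$-valued $(1,1)$-current $T_j$. In a local flat frame, $T_j$ is a combination, with nonzero constant coefficients, of the currents of integration on the local branches of $D_j$.

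Suppose $T=\sum a_jT_j$ is zero in $H^2(M,L^t)$. Gluing local potentials with a partition of unity writes $T$ as a smooth closed $(1,1)$-form plus $dd^c$ of a distribution. The smooth form is exact, so Theorem A gives $T=dd^c\varphi$ for an $L^t$-valued distribution $\varphi$.

By the Poincaré–Lelong formula, locally
$$\varphi=\sum c_i\log|f_i|+(\text{a pluriharmonic function}),$$
where the $f_i$ define the local branches. So $\partial\varphi$ is a holomorphic section of $E\otimes L^t$, and it vanishes by Lemma 2. Then $T=0$, and all $a_j$ vanish. The classes $[T_j]$ are thus linearly independent, and $r\le b_2(\theta)$. ∎

## 5. Proof of Theorem C

Put $X_s=\{\psi>s\}$, and let $\mathcal C_s$ be its set of connected components. Call a component *high* if $\psi$ is unbounded on it.

There is $R>0$ such that every $x\in X$ is the origin of a path along which $\psi>\psi(x)-R$ and $\psi\to+\infty$. To see this, fix a loop in $M$ on which $\theta$ has negative integral. Join the image of $x$ to this loop by a path of bounded length, go around the loop forever, and lift to $X$.

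Consequently every component of $X_s$ which meets $X_{s+R}$ is high. If some $X_s$ has two high components, then so does $X_{s'}$ for all $s'>s$. Since $\gamma X_s=X_{s+\lambda(\gamma)}$, the same then holds for all real $s'$.

**Assume, for a contradiction, that every $X_s$ has at least two high components.** Constants below do not depend on $s$.

### Step 1. Harmonic functions attached to the components

Fix a smooth $\xi:\mathbb R\to[0,1]$ equal to $0$ on $(-\infty,1]$ and to $1$ on $[2,\infty)$. For $U\in\mathcal C_s$, put
$$g_U=\xi(\psi-s)\,1_U\in C^\infty(X).$$
Also put $b(r)=\min(1,e^{-mr})$.

**Lemma 3.** *There are harmonic functions $h_U:X\to[0,1]$ with $\gamma^*h_{\gamma U}=h_U$ such that*
$$\sum_{U\in\mathcal C_s}|h_U-g_U|\le C\,b(\psi-s),\qquad
\sum_{U\in\mathcal C_s}|\nabla^jh_U|\le C_j\,b(\psi-s)\quad(j\ge1).\tag{4}$$

*Proof.* The function $f_s=\sum_U|\Delta_\psi g_U|=|\Delta_\psi\xi(\psi-s)|$ is uniformly bounded and supported in $\{1\le\psi-s\le2\}$.

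Let $w>0$ be the first eigenfunction of $-\Delta+\frac{m^2}4|\theta|^2$ on $M$. Its eigenvalue $\kappa$ is positive because $\theta\not\equiv0$. Since $\Delta\psi=0$,
$$e^{m\psi/2}\,\Delta_\psi\,e^{-m\psi/2}=\Delta-\tfrac{m^2}4|\theta|^2.$$
Thus $W_s=e^{-m(\psi-s)/2}w$ satisfies $\Delta_\psi W_s=-\kappa W_s$. By (2), the function
$$B_s=C'\min\bigl(C'',\ W_s,\ C''e^{-m(\psi-s)}\bigr)$$
is positive and superharmonic. Choose $C''$ so that the minimum is $W_s$ on $\{0\le\psi-s\le3\}$. Then choose $C'$ so that $\Delta_\psi B_s\le-f_s$. We have $B_s\le C\,b(\psi-s)$.

Exhaust $X$ by smoothly bounded, relatively compact domains, and let $G_i$ be their Dirichlet Green operators for $-\Delta_\psi$. The maximum principle gives $G_if_s\le B_s$. The kernels of the $G_i$ increase to the kernel of the minimal Green operator $G$. This operator commutes with $\Gamma$, and $Gf_s\le B_s$. Set
$$h_U=g_U+G(\Delta_\psi g_U).$$
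It is the limit of the harmonic functions with boundary values $g_U$ on the exhausting domains. So it is harmonic, with values in $[0,1]$. Equivariance and the first estimate follow.

The operator $\Delta_\psi$ descends to $M$, so interior elliptic estimates are uniform on $X$:
$$|\nabla^jh_U(x)|\le C_j\int_{B(x,1)}|h_U(y)-g_U(x)|\,dy.$$
The sum $\sum_U|g_U(y)-g_U(x)|$ is at most $2$. It vanishes on $B(x,1)$ if $\psi(x)-s>2+\max|\theta|$. Summing over $U$ and using the first estimate gives the second. ∎

If $U$ is high, (4) shows that $h_U$ takes values near $1$ in $U$ and values near $0$ in any other high component. So $h_U$ is nonconstant, and $0<h_U<1$.

For an expression $S(h)$ in $h$ and its derivatives, define
$$[S]_a=\int_{\mathbb R}e^{-as}\sum_{U\in\mathcal C_s}S(h_U)\,ds.$$
The integrand is jointly measurable in $s$ and the point of $X$. Indeed, for fixed $p$, the set of pairs $(s,y)$ with $p,y$ in one component of $X_s$ is open. We can enumerate the components using a countable dense set of points $p$, and then use the Green formula for $h_U$.

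Equivariance shows that $[S]_a$ has weight $-a$. By (4), the integral converges locally uniformly, with all derivatives, in the following two cases:

* $S(h)$ is quadratic in the derivatives of $h$, and $0<a<2m$;
* $S(h)=h(1-h)$, and $0<a<m$.

For the second case, use $h_U(1-h_U)\le g_U(1-g_U)+|h_U-g_U|$.

### Step 2. For almost every $s$, all the $h_U$ are pluriharmonic

Let $0<\varepsilon<1$ and $a=n-2+\varepsilon$. The form
$$\tau=e^{\varepsilon\psi}\,[d^ch\wedge dd^ch]_a\wedge\tilde\omega^{n-2}$$
has weight $0$, and
$$d\tau=e^{a\psi}\,\bigl[(dd^ch)^2+\varepsilon\,d\psi\wedge d^ch\wedge dd^ch\bigr]_a\wedge\omega^{n-2}.$$

Since $h_U$ is harmonic, $dd^ch_U$ is primitive. Therefore
$$(dd^ch_U)^2\wedge\omega^{n-2}=-c_n|dd^ch_U|^2\omega^n,\qquad c_n>0.$$
Stokes' theorem on $M$, the Cauchy–Schwarz inequality and (4) give
$$\int_Me^{a\psi}\bigl[|dd^ch|^2\bigr]_a\,\omega^n
\le C\varepsilon^2\int_Me^{a\psi}\bigl[|dh|^2\bigr]_a\,\omega^n
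\le C\varepsilon^2\int_{\mathbb R}e^{ar}b(r)^2\,dr.$$
The last integral equals $1/a+1/(2m-a)$, which is at most $2/\varepsilon$. Let $\varepsilon\to0$. By Fatou's lemma and Fubini's theorem, for almost every $s$ we have $dd^ch_U=0$ for all $U\in\mathcal C_s$.

### Step 3. The function $V$ is pluriharmonic

For $0<a<m$, put $v_a=[h(1-h)]_a$. This is a positive function of weight $-a$. By Step 2,
$$dd^cv_a=-2\,[dh\wedge d^ch]_a\le0.\tag{5}$$

Normalize the functions $e^{a\psi}v_a$ to be probability densities on $M$. Along a sequence $a\to m$, they converge weakly to a probability measure, which we regard as a distribution $\mu$. Then $V\mu$ has weight $-m$, and $dd^c(V\mu)\le0$.

The current $d^c(V\mu)\wedge\tilde\omega^{m}$ has weight $0$, so
$$\int_Mdd^c(V\mu)\wedge\tilde\omega^m=0.$$
Hence $dd^c(V\mu)=0$. In particular $\mu$ is smooth, and
$$0=V^{-1}\Delta_\psi(V\mu)=\Delta\mu-m\nabla\psi\cdot\nabla\mu.$$
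By the maximum principle on $M$, $\mu$ is a positive constant. Thus $V$ is pluriharmonic.

Write $V=\operatorname{Re}z$, where
$$z:X\to\mathbb H=\{\operatorname{Re}>0\}$$
is holomorphic and nonconstant. Then
$$\gamma^*z=e^{-m\lambda(\gamma)}z+i\beta(\gamma),\qquad\beta(\gamma)\in\mathbb R.\tag{6}$$

Fix $a\in(0,m)$. The form $\Theta=V^\ell\,dV\wedge d^cV\wedge\tilde\omega^{n-2}$ is closed for every real $\ell$. Choose $\ell$ so that $\Theta$ has weight $a$. Then $\int_Mdd^cv_a\wedge\Theta=0$. The form $dh\wedge d^ch\wedge\Theta$ is $|\partial h\wedge dz|^2$ times a positive volume form. So (5) gives $\partial h_U\wedge dz=0$ for almost every $s$ and all $U\in\mathcal C_s$.

Fix $s$ for which this conclusion and that of Step 2 hold, and fix a high component $U\in\mathcal C_s$. Then
$$h_U=\operatorname{Re}F,\qquad F\in\mathcal O(X),\qquad dF\wedge dz=0.$$

### Step 4. No connected component of a fibre of $z$ lies in $\{dz=0\}$

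The set $\{dz=0\}$ is the preimage of the compact analytic set $Z=\{\theta=0\}\subset M$. The function $z$ is constant on each of its connected components.

Suppose a connected component $Y$ of a fibre lies in $\{dz=0\}$. Then $Y$ is a connected component of $\{dz=0\}$, and it covers a connected component $Z_0$ of $Z$. If $\gamma Y=Y$, the affine map in (6) fixes a point of $\mathbb H$, so it is the identity.

Choose an open neighbourhood $O$ of $Z_0$ which deformation retracts onto $Z_0$. The component of its preimage containing $Y$ has the same stabilizer as $Y$. So $z$ descends to $O$, and $\theta=\frac1m\,d\log\operatorname{Re}z$ is exact on $O$.

Now $Z_0$ is a compact connected component of a fibre of $z:O\to\mathbb C$. Choose a neighbourhood $O'\Subset O$ of $Z_0$ whose boundary misses that fibre. For every $c$ close to $z(Z_0)$, the hypersurface $\{z=c\}\cap O'$ is compact. It is nonempty because $z$ is open. This gives infinitely many Lee-exact prime divisors, contrary to Theorem B(2).

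### Step 5. $F$ is a function of $z$

*Locally.* Where $dz\ne0$, the equation $dF\wedge dz=0$ says that $F$ is locally a holomorphic function of $z$.

For arbitrary $p\in X$, choose a small holomorphic disc through $p$ on which $z$ is nonconstant. The image of its germ under $(z,F)$ is an irreducible germ of plane curve $\{Q=0\}$. The disc contains points arbitrarily close to $p$ at which the restriction of $dz$ is nonzero. The function $Q(z,F)$ vanishes on a neighbourhood in $X$ of each such point, so it vanishes identically near $p$.

Lift $(z,F)$ to the normalization of the curve. This gives a nonconstant holomorphic function $\zeta$ near $p$ with
$$\zeta(p)=0,\qquad z=z(p)+\zeta^k,\qquad F=\phi(\zeta),$$
where $u\mapsto(u^k,\phi(u))$ is injective.

If $k=1$, then $F$ is a function of $z$ near $p$. If $k>1$, then, since $\zeta$ is open, $F$ fails to be a function of $z$ near every point of $\{\zeta=0\}$. The set of points of failure is therefore open and closed in each fibre of $z$. It lies in $\{dz=0\}$, so it is empty by Step 4.

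Thus every $x\in X$ determines a holomorphic germ $\Phi_x$ at $z(x)$, with $F=\Phi_x\circ z$ near $x$.

*Globally.* For $p\in X$, choose a holomorphic disc $\delta_p=\{|u|<r\}$ centred at $p$ on which $z=z(p)+u^j$ for some $j\ge1$. The restriction of $F$ is invariant under $u\mapsto e^{2\pi i/j}u$ near $0$, hence on all of $\delta_p$. So $\Phi_p$ extends to the round disc $z(\delta_p)$, and every germ of the extension is $\Phi_y$ for some $y\in\delta_p$.

Choose a connected open neighbourhood $O_p$ of $p$ with $z(O_p)\Subset z(\delta_p)$. By the identity theorem, $F=\Phi_p\circ z$ on $O_p$.

The choices of $\delta_p$ and $O_p$ depend only on $z$, so by (6) their $\Gamma$-translates have the same properties. The translates of finitely many $O_p$ cover $X$, and $\Gamma$ acts on $\mathbb H$ by hyperbolic isometries. Hence there is $\rho>0$ such that every $\Phi_x$ extends to the hyperbolic disc of radius $\rho$ about $z(x)$, with all germs of the extension again of the form $\Phi_y$.

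It follows that $\Phi_x$ continues along every path in $\mathbb H$ starting at $z(x)$, and that $z$ is surjective. By the monodromy and identity theorems, $F=\Phi\circ z$ for some $\Phi\in\mathcal O(\mathbb H)$.

### Step 6. The contradiction

By (4), for large $T$ we have $|h_U-1_U|<1/2$ on $X_T$. The image $z(X_T)$ is the connected strip $\{0<\operatorname{Re}<e^{-mT}\}$. On this strip $\operatorname{Re}\Phi$ never equals $1/2$.

However, $\operatorname{Re}\Phi$ takes values above $1/2$ there because $U$ is high. It takes values below $1/2$ because there is another high component. This is a contradiction.

Therefore each $X_s$ has exactly one high component, and this component contains $X_{s+R}$.

### Step 7. The fundamental group

Fix $x_0\in X_R$. If $\lambda(\gamma)\ge0$, then $x_0$ and $\gamma x_0$ are joined by a path in $X_0$. Approximate this path by points of the orbit $\Gamma x_0$. For a suitable finite generating set, we obtain a path from $1$ to $\gamma$ in the Cayley graph on which $\lambda\ge-R'$. Neither the generating set nor $R'$ depends on $\gamma$.

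Choose a generator $g$ with $\lambda(g)>0$, and an integer $j$ with $j\lambda(g)\ge R'$. Go from $1$ to $g^j$ through powers of $g$. Then follow the left translate by $g^j$ of the above path from $1$ to $g^{-j}\gamma g^j$. Finally descend from $\gamma g^j$ to $\gamma$. This path stays in $\{\lambda\ge0\}$, so $[\lambda]\in\Sigma^1(\Gamma)$.

We now use two facts from [BNS]. The set $\Sigma^1(\Gamma)$ is open in the sphere of characters. If it contains the ray of a surjection $\Gamma\to\mathbb Z$, then $\Gamma$ is an ascending HNN extension of a finitely generated group. Such rays are dense, which completes the proof. ∎

## 6. Proof of Corollary D

(1) A finitely presented ascending HNN extension of a finitely generated group has $b_1^{(2)}=0$ [H, Lemma 2.1]. The deficiency of a finitely presented group is at most $1+b_1^{(2)}$.

(2) For nontrivial groups $A$ and $B$,
$$b_1^{(2)}(A*B)\ge1-|A|^{-1}-|B|^{-1}.$$
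This is positive unless both groups have order two, in which case $\operatorname{Hom}(A*B,\mathbb R)=0$. This settles the strict case. The Kähler case is Gromov's theorem [Gr, ABR].

(3) The manifold $N_n$ is stably parallelizable, even-dimensional and of Euler characteristic zero. Hence it is parallelizable. Every closed almost complex manifold with $b_1>0$ is locally conformally symplectic [EM].

Suppose a compact LCK manifold is homotopy equivalent to $N_n$. It is strict, since $b_1=1$. The complement of a point in $N_n$ is homotopy equivalent to a wedge of spheres. For any flat line bundle and $2\le k\le2n-2$, restriction identifies the $k$-th cohomology of $N_n$ with the sum of the $k$-th cohomologies of these spheres.

Thus $H^2(N_n,L^t)\ne0$. On the other hand, every cup product of two positive-degree classes which lands in degree $2n-2$ vanishes, because it vanishes on each sphere. For $n\ge3$, this contradicts Theorem A(3) with $k=2$. ∎

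## References

[ABR] D. Arapura, P. Bressler, M. Ramachandran, *On the fundamental group of a compact Kähler manifold*, Duke Math. J. 68 (1992).

[BNS] R. Bieri, W. Neumann, R. Strebel, *A geometric invariant of discrete groups*, Invent. Math. 90 (1987).

[D] T. Delzant, *L'invariant de Bieri–Neumann–Strebel des groupes fondamentaux des variétés kählériennes*, Math. Ann. 348 (2010).

[EM] Y. Eliashberg, E. Murphy, *Making cobordisms symplectic*, J. Amer. Math. Soc. 36 (2023).

[Ga] P. Gauduchon, *La 1-forme de torsion d'une variété hermitienne compacte*, Math. Ann. 267 (1984).

[GO] G. Gentili, A. Otiman, *On the existence of special Hermitian metrics on lcK manifolds*, arXiv:2612.03955.

[Go] R. Goto, *On the stability of locally conformal Kähler structures*, J. Math. Soc. Japan 66 (2014).

[Gr] M. Gromov, *Sur le groupe fondamental d'une variété kählérienne*, C. R. Acad. Sci. Paris 308 (1989).

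[H] J. Hillman, *Four-manifolds, geometries and knots*, Geom. Topol. Monogr. 5 (2002).

[IO] N. Istrati, A. Otiman, *De Rham and twisted cohomology of Oeljeklaus–Toma manifolds*, Ann. Inst. Fourier 69 (2019).

[KK] G. Kokarev, D. Kotschick, *Fibrations and fundamental groups of Kähler–Weyl manifolds*, arXiv:0811.1952.

[LLMP] M. de León, B. López, J. C. Marrero, E. Padrón, *On the computation of the Lichnerowicz–Jacobi cohomology*, J. Geom. Phys. 44 (2003).

[MM] A. Moroianu, S. Moroianu, *On pluricanonical locally conformally Kähler manifolds*, IMRN (2017).

[NR] T. Napier, M. Ramachandran, *Filtered ends, proper holomorphic mappings of Kähler manifolds to Riemann surfaces, and Kähler groups*, Geom. Funct. Anal. 17 (2008).

[OT] K. Oeljeklaus, M. Toma, *Non-Kähler compact complex manifolds associated to number fields*, Ann. Inst. Fourier 55 (2005).

[Ot] A. Otiman, *Morse–Novikov cohomology of locally conformally Kähler surfaces*, Math. Z. 289 (2018).

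[OV1] L. Ornea, M. Verbitsky, *Structure theorem for compact Vaisman manifolds*, Math. Res. Lett. 10 (2003).

[OV2] L. Ornea, M. Verbitsky, *Morse–Novikov cohomology of locally conformally Kähler manifolds*, J. Geom. Phys. 59 (2009).

[OV3] L. Ornea, M. Verbitsky, *Topology of locally conformally Kähler manifolds with potential*, IMRN (2010).

[OV4] L. Ornea, M. Verbitsky, *LCK rank of locally conformally Kähler manifolds with potential*, J. Geom. Phys. 107 (2016).

[OVV] L. Ornea, M. Verbitsky, V. Vuletescu, *Weighted Bott–Chern and Dolbeault cohomology for LCK-manifolds with potential*, J. Math. Soc. Japan 70 (2018).

[P] G. Perri, *Hodge decomposition for Kato manifolds*, arXiv:2601.12113.

[PSY] C. Pan, L. Sheng, H. You, *Weight-degree positivity for strict locally conformally Kähler manifolds*, arXiv:2612.01497.

[Si] C. Simpson, *Lefschetz theorems for the integral leaves of a holomorphic one-form*, Compositio Math. 87 (1993).

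[St] M. Stanciu, *On products of locally conformally Kähler manifolds*, arXiv:2609.05964.

[T] C. H. Taubes, *Gauge theory on asymptotically periodic 4-manifolds*, J. Differential Geom. 25 (1987).
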